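\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BE}{\mathbb E}
\newcommand{\BF}{\mathbb F}\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CG}{\mathcal G}\newcommand{\CH}{\mathcal H}\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}\newcommand{\CX}{\mathcal X}
\newcommand{\fc}{\mathfrak c}\newcommand{\fd}{\mathfrak d}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\bF}{\mathbf F}\newcommand{\bV}{\mathbf V}\newcommand{\bx}{\mathbf x}
\newcommand{\bn}{\mathbf n}\newcommand{\bd}{\mathbf d}\newcommand{\bh}{\mathbf h}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\End}{\operatorname{End}}
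\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\ov}{\overline}\newcommand{\wh}{\widehat}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{The stable valuation of Hecke L-values at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute the stable $p$-adic valuation of critical Hecke L-values of a CM field in an $\ell$-adic anticyclotomic family, $\ell\neq p$, without assuming that $p$ is ordinary. The answer is a sum of explicit local terms. It holds at every unramified prime $p$ that is prime to the conductor and exceeds the exponents of the infinity type, and also at every ordinary prime. The main new input is that a Hilbert modular form modulo $p$ of small weight cannot vanish on a Hecke orbit, even a finite one.
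\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $K$ be a CM field, $F$ its maximal totally real subfield, and $\Sigma$ a CM type of $K$. Let $p\neq\ell$ be primes and $\fl$ a prime of $F$ above $\ell$. Write $\Gamma\simeq\BZ_\ell^{[F_\fl:\BQ_\ell]}$ for the maximal torsion-free quotient of the Galois group of the ring class field of $K$ of conductor $\fl^\infty$. We fix embeddings of $\ov\BQ$ into $\BC$ and $\BC_p$. By analogy with Washington's theorem \cite{Wa}, the $p$-adic valuation of a critical Hecke L-value should become constant under twisting by characters of $\Gamma$, and one wants to know the constant.

Following Hida \cite{Hi1} and Hsieh \cite{Hs}, He \cite{He} computed it on a Zariski dense set of twists when $p$ is ordinary. That method needs the CM points to be dense in the Hilbert modular variety modulo $p$. At a non-ordinary prime they are not dense, and at a supersingular prime they form a finite set. We show that the constant is nevertheless given by the same kind of local formula.

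\subsection{Main result}\label{ss:main}
Let $\CX$ be an orbit, under the finite order characters of $\Gamma$, of Hecke characters $\lambda$ of $K$ with
\[\lambda_\infty(z)=\prod_{\sigma\in\Sigma}\sigma(z)^{k+\kappa_\sigma}\,\ov{\sigma(z)}^{\,-\kappa_\sigma},\qquad k\geq1,\quad\kappa_\sigma\geq0 .\]
The critical types with $k\le0$ reduce to these by the functional equation, as in \cite[\S5.1]{He}. Let $\Sigma_p$ be the set of $p$-adic places of $K$ induced by $\Sigma$. Throughout, we assume one of the following.
\begin{itemize}
\item[(G)] $p$ is unramified in $K$, the characters in $\CX$ are unramified above $p$, $k<p$, and $k+\kappa_\sigma\leq p$ for all $\sigma$.
\item[(O)] $\Sigma$ is $p$-ordinary, that is, $\Sigma_p$ is disjoint from its complex conjugate.
\end{itemize}
Condition (G) puts no restriction on how $p$ decomposes. For $k=1$ and $\kappa=0$, the case of CM abelian varieties, its inequalities hold for every $p$, including $2$.

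Let $\fd$ be the different of $F$. In both cases we can fix a purely imaginary $\vartheta\in K$ with $\operatorname{Im}\sigma(\vartheta)>0$ for $\sigma\in\Sigma$ and $2\vartheta\fd^{-1}$ prime to $p$. We normalize L-values as in \cite{He}:
\[\CL(\lambda)=C\prod_{w\in\Sigma_p}G(\lambda_w)\cdot L_f(0,\lambda),\qquad C=\frac{\pi^\kappa\,\Gamma_\Sigma(k\Sigma+\kappa)}{\sqrt{D_F}\,\operatorname{Im}(\vartheta)^\kappa\,\Omega_\infty^{k\Sigma+2\kappa}} .\]
Here $\Omega_\infty$ is the period of a N\'eron differential on the abelian variety $A$ with $A(\BC)=\BC^\Sigma/\CO_K$. The factor $G(\lambda_w)$ is $1$ if $\lambda_w$ is unramified. If $\lambda_w$ has conductor $\varpi^e$ with $e>0$, it is $|\varpi|^e\sum_u\lambda_w(u)\psi_w^0(u)$, where $u$ runs over $\varpi^{-e}(\CO_w/\varpi^e)^\times$ and $\psi^0_w$ has conductor $\CO_w$.

Let $\tau$ be the quadratic character of $K/F$, and $\psi$ the standard character of $F\backslash\BA_F$. Fix a small open ideal $\fc\subset\CO_{F,\fl}$ that $y\mapsto\exp(y/\vartheta)$ identifies with an open subgroup of $\Gamma$. Define $\beta(\lambda)\in F_\fl/\fc^\perp$ by
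\[\lambda_\fl(\exp(y/\vartheta))=\psi_\fl(-\beta(\lambda)y),\qquad y\in\fc .\]
The map $\beta:\CX\to F_\fl/\fc^\perp$ is onto with finite fibres. So the sign $\tau_\fl(\beta(\lambda))$ is defined for all but finitely many $\lambda$, and it sorts them into two classes $\CX^\pm$. The class $\CX^-$ is empty if $\fl$ splits. Fix $r_0\ge1$ such that $\tau_\fl$ is trivial on $1+\fl^{r_0}$. For $r\geq r_0$ and $|\beta|$ large we have the finite nonempty \emph{cell}
\[\CX(\beta,r)=\{\lambda\in\CX:\ \beta(\lambda)\in\beta(1+\fl^r)\}.\]

Let $v\neq\fl$ be a finite place of $F$ that does not split in $K$. Then $\lambda_v$ is the same for all $\lambda\in\CX$. For $\eta\in F_v^\times$ put
\[W_v(\eta)=L(0,\lambda_v)\int_{F_v}\lambda_v^{-1}(\vartheta+y)\psi_v(-\eta y)\,dy,\qquad m_v^\pm=\inf_{\tau_v(\eta)=\pm1}\ord_p\big(|\eta|_v^{1-k}W_v(\eta)\big),\]
where the integral is taken over a large ball. We will see that $m_v^\pm\geq0$, and that $m_v^+=0$ for almost all $v$. For a sign $\epsilon$ define
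\begin{equation}\label{eq:mu}
\mu^\epsilon=\inf\Big\{\sum_vm_v^{\epsilon_v}\ :\ \epsilon_v=+\text{ for almost all }v,\ \ \prod_v\epsilon_v=\epsilon\Big\}\in\BQ_{\geq0}\cup\{\infty\}.
\end{equation}

\begin{thm}\label{main}
Assume \textup{(G)} or \textup{(O)}, and let $\epsilon$ be a value of $\tau_\fl$.
\begin{enumerate}
\item We have $\ord_p\CL(\lambda)\geq\mu^\epsilon$ for all but finitely many $\lambda\in\CX^\epsilon$.
\item Fix $r\geq r_0$. If $\tau_\fl(\beta)=\epsilon$ and $|\beta|$ is large enough, then $\ord_p\CL(\lambda)=\mu^\epsilon$ for some $\lambda\in\CX(\beta,r)$. The $\lambda\in\CX^\epsilon$ with $\ord_p\CL(\lambda)=\mu^\epsilon$ are Zariski dense.
\item If $F_\fl=\BQ_\ell$, then $\ord_p\CL(\lambda)=\mu^\epsilon$ for all but finitely many $\lambda\in\CX^\epsilon$.
\end{enumerate}
\end{thm}

In (2), $\CX$ is identified with the $\ell$-power torsion of a torus by any base point and any basis of $\Gamma$.

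Put $\lambda^*=\lambda|\cdot|_K^{-1/2}$. We call $\CX$ \emph{self-dual} if $\lambda^*|_{\BA_F^\times}=\tau$. We call it \emph{residually self-dual} if $\lambda^*(\varpi_v)\equiv\tau(\varpi_v)$ modulo the maximal ideal $\fm$ of $\ov\BZ_p$ for almost all places $v$ of $F$. Set
\[\mu_0=\sum_v\ \inf_{x\in K_v^\times}\ord_p(\lambda_v(x)-1),\]
the sum being over the non-split $v\neq\fl$ at which $\lambda$ is ramified.

\begin{cor}\label{cor}
Assume \textup{(G)} or \textup{(O)}.
\begin{enumerate}
\item If $\CX$ is not residually self-dual, then $\mu^+=\mu^-=\mu_0$.
\item If $\CX$ is self-dual, then, up to finitely many characters, the nonempty classes $\CX^\epsilon$ are the level sets of the root number. On root number $+1$ we have $\mu^\epsilon=\mu_0$.
\item The stability conjecture \cite[Conj.~1.3]{He} holds.
\end{enumerate}
\end{cor}

Theorem 1.5 of \cite{He} gives Zariski density in case (O), for one of the two signs, under the hypothesis $p\nmid2D_F$ and further conditions at $\fl$. The principal novelty of Theorem \ref{main} is case (G).

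\subsection{Strategy of proof}
The L-values are toric periods of an Eisenstein series, and $\mu^\epsilon$ is the least valuation of its Fourier coefficients on the relevant components. After dividing by $p^{\mu^\epsilon}$, we follow the plan of Sinnott \cite{Si} and Hida \cite{Hi1}. It shows that if Theorem \ref{main}(2) fails, then a derivative of the Eisenstein series vanishes modulo $p$ on the $\fl$-power Hecke orbit of a CM point. The density statement needed for this is Theorem \ref{density}.

In case (O) the orbit is dense, and we are done. In case (G) we use the following result, extended in \S\ref{ss:small} to derivatives and to weight $p-1$.

\begin{thm}\label{bpf}
Let $p$ be unramified in $F$, and let $f\neq0$ be a modular form modulo $p$ on a connected Hilbert modular variety, of level prime to $p$ and parallel weight $1\le k\leq p-2$. Then $f$ does not vanish identically on the $\mathrm{SL}_2(F_\fl)$-orbit of any point.
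\end{thm}

The Hasse invariant shows that this bound is sharp. The common zero locus of the translates of $f$, if nonempty, contains a supersingular point. We pass a rational curve through that point on which the Hecke orbit has more points than $f$ can have zeros. Moving along such curves, we reach the superspecial locus. The partial Hasse invariants then force $k\geq p-1$.

\subsection{Related works}
Hida's density theorem was corrected in \cite{Hi2}, in a form that yields infinitely many twists. For self-dual characters, $F_\fl=\BQ_\ell$ and ordinary $p\nmid6D_F$, Burungale, He, Tian and Ye \cite{BHTY} reach all but finitely many twists, under a condition at $\fl$. The non-ordinary results that we know of are for $F=\BQ$ and self-dual characters. They are due to Finis \cite{Fi} and to Burungale, He, Kobayashi and Ota \cite{BHKO}.

Several of our tools come from elsewhere. Lemma \ref{stable} adapts Chai's arguments at supersingular points \cite{Ch2}, \cite[\S9]{CO}. Lemma \ref{mono} uses ideas of Ribet \cite{Ri} and Chai \cite{Ch3}; see \cite{LS} for a related use of monodromy. The supersingular case of Theorem \ref{density} is deduced from Cornut--Vatsal \cite{CV}. Restricting modular forms to the supersingular locus goes back to Serre \cite{Se}. The projective lines from which we build our curves are those of \cite{TX}, and they were used to bound weights in \cite{DK}. A partition similar to our cells appears in \cite{BHTY}.

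\subsection{Further questions}
We do not determine the valuation at non-ordinary primes outside (G). Some bound on the weight is necessary, since the formula fails for $k=p+1$ (Remark \ref{sharp}). The case $k=p$ is left open.

In higher rank we do not know whether the exceptional characters have density zero. They need not be finite in number. Let $\lambda_0$ be self-dual of root number $-1$ over an imaginary quadratic field $K_0$ in which $\ell$ splits, with conductor prime to $\ell$. Let $F$ be a real quadratic field in which $\ell$ is inert and all primes dividing the level of $\lambda_0$ split. The base change of $\lambda_0$ to $K_0F$ lies in a family of root number $+1$, but its L-value vanishes at every twist that comes from $K_0$.

\subsection{Organization}
Section \ref{s2} studies Hecke orbits and proves Theorem \ref{bpf}. Section \ref{s3} treats the density of CM points. Section \ref{s4} constructs the Eisenstein series and determines its divisibility. The main results are proved in \S\ref{s5}.

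\subsection{Notations}
Put $d=[F:\BQ]$ and $\BF=\ov\BF_p$. A superscript $(p)$ removes the components above $p$. The measures on $F_v$ and $F_v^\times$ give $\CO_v$ and $\CO_v^\times$ volume $1$. Let $G=\operatorname{Aut}_F(K)\supset K^\times$, let $G^1$ be the kernel of the determinant, and put $\CG=G^1(F_\fl)$. In the coordinates $x\vartheta+y$ on $K$, define
\[\bn(b)(x,y)=(x,y+bx),\qquad\bd(a)(x,y)=(x,ay),\qquad\bh(a)=a^{-1}\bd(a^2).\]
For $c,s\in F_\fl$ we then have
\begin{equation}\label{eq:conj}
\bh(a)^{-1}(c+s/\vartheta)\bh(a):\ (x,y)\longmapsto(cx+a^2s\vartheta^{-2}y,\ cy+a^{-2}sx).
\end{equation}

\section{Hecke orbits on the Hilbert modular variety modulo $p$}\label{s2}
We fix the moduli problem in \S\ref{ss:mod}, and study Hecke-stable subsets in \S\ref{ss:stable}. Forms of small weight are treated in \S\ref{ss:small}.

\subsection{The moduli scheme}\label{ss:mod}
The $F$-bilinear alternating form on $K$ with $\langle\vartheta,1\rangle=1$ defines, up to sign, a quasi-polarization of $A$. It is prime to $p$ by the choice of $\vartheta$. For a small compact open $U=U_\fl U^\fl\subset G^1(\BA_{F,f}^{(p)})$, consider the prime-to-$p$ isogeny classes of quadruples $(B,\iota,\phi,\eta U)$ over $\ov\BZ_p$-schemes. Here $B$ is an abelian scheme of dimension $d$ with an action $\iota$ of $\CO_F$, and $\phi$ is a compatible prime-to-$p$ polarization. The level structure $\eta$ is an $F$-linear isomorphism from $V^{(p)}A=\BA_{K,f}^{(p)}$ to $V^{(p)}B$ that respects the Weil pairings.

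This problem is represented by the Deligne--Pappas model of a connected Hilbert modular variety. Its special fibre $X_U$ is irreducible, and is smooth if $p\nmid D_F$ \cite{Ra,DP}. The transition maps are finite \'etale. We write $X=\varprojlim_UX_U$ and $X_{U^\fl}=\varprojlim_{U_\fl}X_U$. The groups $G^1(\BA_{F,f}^{(p)})$ and $\CG$ act on these on the right through $\eta$.

For $B$ over $\BF$, the algebra $D=\End^0_F(B)$ is semisimple, $D\otimes_FF_\fl$ embeds in $M_2(F_\fl)$, and the Rosati involution is the main involution. If $D$ is noncommutative, it is a totally definite quaternion algebra. A Frobenius endomorphism then lies in $F$, so $B$ is supersingular. Conversely, by Noether--Skolem, a supersingular $B$ is $F$-linearly isogenous to $E\otimes\CO_F$, where $E$ is a fixed supersingular elliptic curve.

Below, $Y_U\to X_U$ denotes one of three schemes:
\begin{itemize}
\item $X_U$ itself;
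\item the Igusa variety of embeddings $\mu_{p^N}\otimes\fd^{-1}\hookrightarrow B$;
\item for $p\nmid D_F$, the scheme of $\CO_F\otimes\CO$-bases of $H^1_{\rm dR}(B)$ whose first member generates the Hodge bundle.
\end{itemize}
Each is of finite type, is compatible with pullback in the tower, and carries the Hecke action.

\subsection{Stable subsets}\label{ss:stable}
\begin{lem}\label{approx}
Let $(B,\iota,\phi,\eta)$ and $(B',\iota',\phi',\eta')$ be supersingular points of $X$. Let $j$ be an isomorphism of their polarized $p$-divisible groups with $\CO_F$-action, and let $M\geq1$. Then there is a prime-to-$p$ quasi-isogeny $b:B\to B'$, respecting the actions and the polarizations, with $b\equiv j\pmod{p^M}$ and $b\eta\in\eta'\CG U$.
\end{lem}
\begin{proof}
An $F$-linear isogeny $B\to B'$ multiplies the polarization by a totally positive element of $F$. This element is a reduced norm from $D$ by the Hasse--Schilling theorem. So the quasi-isogenies that respect the polarizations form a trivial torsor under the norm one group $D^1$. Apply strong approximation to $D^1$, which is isotropic at $\fl$.
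\end{proof}

Call a closed subset of $X$ \emph{stable} if it is stable under $\CG U$ for some $U$.

\begin{lem}\label{stable}
\begin{enumerate}
\item Every nonempty stable subset contains a supersingular point.
\item The $\CG$-orbit of an ordinary point is dense in the ordinary locus of $X_U$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $Z$ be a minimal nonempty closed $\CG U$-stable subset, with image $Z_U$ in $X_U$. The variety $X_U$ is finite over a Siegel moduli space, whose Ekedahl--Oort strata are quasi-affine \cite{Oo2}. Their preimages are Hecke-stable. By minimality, each one that meets $Z$ is dense in $Z$. Hence $Z_U$ lies over a single stratum.

Suppose that $Z_U$ is infinite. Then there is a non-isotrivial semi-abelian scheme over a smooth projective curve, whose good reduction locus maps to $Z_U$. The field $F$ acts on the rational character group of the toric part of a bad fibre. So such a fibre is a torus, and the generic fibre is then ordinary. If the stratum is not the ordinary one, the whole curve therefore maps to a quasi-affine variety, which is impossible. If it is the ordinary one, the Hasse invariant has no zero on the curve. This contradicts the positivity of the Hodge bundle \cite[Ch.~XI]{MB}.

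Thus $Z_U$ is finite. For a closed point of $Z$, the group $\CG$ is then a finite union of double cosets $D^1gU_\fl$. No torus is cocompact in $\CG$, so $D$ is noncommutative.

(2) By Chai's theorem \cite[\S5]{Ch2}, \cite[\S9]{CO}, the $G^1(\BA_{F,f}^{(p)})$-orbit of an ordinary point is dense in the ordinary locus. It is enough to show that $Z\subset Zh^{-1}$ for every stable $Z$ and every $h\in G^1(\BA_{F,f}^{(p)})$.

Let $\tilde y$ be a point of the reduced scheme $Z$ with values in an Artinian local $\BF$-algebra, whose reduction $y$ is supersingular. Apply Lemma \ref{approx} to $y$, $yh$ and $j=1$. For $M$ large, $b$ lifts to the deformation, so $\tilde y\in\tilde yh\CG U$. Hence $Z\subset Zh^{-1}$ near each supersingular point, at any level where both sets are defined. The closure of $Z\setminus Zh^{-1}$ is therefore stable and has no supersingular point. It is empty by (1).
\end{proof}

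\begin{lem}\label{mono}
Let $\xi$ be a point of the scheme $Y_{U^\fl}^r$, and let $B_1,\dots,B_r$ be the abelian varieties over an algebraic closure of its residue field. Let $n\in\fsl_2(F_\fl)^r$ have nonzero nilpotent components. Suppose that
\begin{itemize}
\item[(i)] $\End^0_F(B_1\times\dots\times B_r)=F^r$;
\item[(ii)] the set $\xi\exp(F_\fl n)$ has finite image in $Y_U^r$.
\end{itemize}
Then $\xi$ is fixed by $\CG^r$.
\end{lem}
\begin{proof}
Let $H\subset\CG^r$ be the stabilizer of $\xi$, and $\fh$ its Lie algebra over $\BQ_\ell$. Then $H\cap U_\fl^r$ is the image of the Galois group of $\BF(\xi_U)$ acting on $\bigoplus V_\fl B_i$, where $\xi_U$ is the image of $\xi$ in $Y^r_U$. Descend the $B_i$ to a finitely generated field $L$ with $L\BF=\BF(\xi_U)$. Let $\fg$ be the Lie algebra of the image of the Galois group of $L$. Then $[\fg,\fg]\subset\fh$.

Over finitely generated fields of characteristic $p$, rational Tate modules are semisimple, and their Galois homomorphisms are spanned by homomorphisms of abelian varieties (Zarhin, Mori; see \cite[XII.2.5]{MB}). By (i), the $V_\fl B_i$ are absolutely irreducible and pairwise non-isomorphic $F_\fl\fg$-modules. Their traces agree, by the Weil pairing. Hence the traceless part of $F_\fl\fg$ maps onto each factor $\fsl_2(F_\fl)$, with pairwise distinct kernels. It follows that $F_\fl\fh=\fsl_2(F_\fl)^r$. In particular $\fh$ is semisimple.

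Let $w$ span the top exterior power of $\fh$ over $\BQ_\ell$. The group $H$ preserves the Killing form, so it fixes $w$ up to sign. By (ii), $\exp(F_\fl n)$ lies in the product of $H$ and a compact set. So the polynomial map $b\mapsto\operatorname{Ad}(\exp(-bn))w$ is bounded, hence constant. This gives $[F_\fl n,\fh]\subset\fh$. The largest $F_\fl$-subspace of $\fh$ is an ideal of $F_\fl\fh$, and it contains $[n,\fsl_2(F_\fl)^r]$. It is therefore everything, and $H$ is open.

The same holds for the translates of $\xi$, so their fibres over $Y^r_U$ are finite. By (ii), the orbit of $\xi$ under the divisible group $\exp(F_\fl n)$ is finite, hence trivial. Let $H_i$ be the intersection of $H$ with the $i$-th factor. Its normalizer in $\CG$ is open and contains a full unipotent subgroup, so it is $\CG$. Thus $H_i$ is open and normal, and $H_i=\CG$.
\end{proof}

\subsection{Forms of small weight}\label{ss:small}
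In this subsection $p\nmid D_F$. The de Rham bundle is a sum of planes $\CH_\sigma$, of trivial determinant, containing the Hodge lines $\omega_\sigma$. Put $\underline\omega=\bigotimes\omega_\sigma$. It extends to an ample bundle on the normal minimal compactification \cite{Ch1}. A form of weight $k$ is a section of $\underline\omega^k$ there.

Let $\fp\mid p$ have residue degree $n$. Number the embeddings above $\fp$ as $\sigma_i$, $i\in\BZ/n$, with $\sigma_i\equiv\sigma_{i-1}^p$. In the contravariant Dieudonn\'e module $M=\bigoplus M_\sigma$ of a point, the lattices $\bF M_{i-1}$ and $\bV M_{i+1}$ have colength one in $M_i$, and $\omega_i=\bV M_{i+1}/pM_i$.

The partial Hasse invariant is a section of $\omega_{i-1}^p\omega_i^{-1}$. Its divisor $H_i$ is the locus $\bF M_{i-1}=\bV M_{i+1}$, and on it
\begin{equation}\label{eq:onH}\omega_i\simeq\omega_{i-1}^{-p}.\end{equation}
The $H_\sigma$ are smooth and proper, and they meet transversally \cite{GO}. Their common intersection is the superspecial locus.

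\begin{prop}\label{ssp}
Let $f\neq0$ be a form of weight $1\le k\leq p-1$ on $X_U$. If $k=p-1$, assume that the average of $f$ over some compact subgroup of a unipotent subgroup of $\CG$ is zero. Then $f$ is nonzero at some superspecial point.
\end{prop}
\begin{proof}
Put $Z_S=\bigcap_{\sigma\in S}H_\sigma$, and let $Z_\emptyset$ be the minimal compactification. Take $S$ maximal such that $f$ is nonzero on some component $Z$ of $Z_S$. Suppose that $\dim Z>0$. By maximality, the divisor $\operatorname{div}(f|_Z)-\sum_{\sigma\notin S}H_\sigma|_Z$ is effective.

Let $x_i$ be the class of $\omega_i$ in $\operatorname{Pic}(Z)_\BQ$. We have $px_{i-1}=x_i+H_i$ for $i\notin S$, and $px_{i-1}=-x_i$ for $i\in S$. Iterating these relations gives
\[[\underline\omega]=\sum_{j\notin S}c_jH_j,\qquad c_j=\sum_{s\geq0}\pm p^{-s-1}\leq\frac1{p-1}.\]
The sign of the $s$-th term is the parity of the number of indices among $j-s,\dots,j-1$ that lie in $S$. For $S=\emptyset$, this formula is just the divisor of the Hasse invariant, so it holds on the compactification. Since $\underline\omega$ is ample, some $H_j$ with $j\notin S$ meets $Z$. By induction, $Z$ contains a superspecial point, so every $H_j$ meets it.

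Our effective divisor has class $\sum_{j\notin S}(kc_j-1)H_j$, and all these coefficients are $\le0$. As $Z$ is projective, the divisor is zero and $kc_j=1$ for all $j\notin S$. This is a contradiction if $k\leq p-2$.

If $k=p-1$, we find that $S$ misses all the embeddings above some $\fp$. So the generic point of $Z$ has positive $p$-rank, while $Z$ contains a supersingular point. By Grothendieck's theorem \cite{Oo1}, an abelian variety of CM type is isogenous to a constant one. Hence the generic abelian variety over $Z$ has $\End^0_F=F$. By Lemma \ref{mono}, a component $\tilde Z$ of the preimage of $Z$ in $X_{U^\fl}$ is $\CG$-stable.

Every linear combination of $\CG$-translates of $f$ vanishes on all the $Z_{S\cup\{\sigma\}}$ with $\sigma\notin S$. By the argument above, on $\tilde Z$ it is zero or has divisor $\sum_{\sigma\notin S}H_\sigma$. So these restrictions span a line, on which $\CG$ must act trivially. This contradicts the hypothesis on the average.
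\end{proof}

The Gauss--Manin connection, followed by the Kodaira--Spencer isomorphism and the projection to $\omega_\sigma^2$, gives a derivation $\nabla_\sigma$ of $\bigotimes\operatorname{Sym}\CH_\sigma$. It is defined over the integral model \cite[\S2.1]{Ka}. For $f$ of weight $k$, the derivative $\nabla^\kappa f$ is a section of $\bigotimes\omega_\sigma^{k+\kappa_\sigma}\otimes\operatorname{Sym}^{\kappa_\sigma}\CH_\sigma$.

Let $P\to X$ be the scheme of tuples of lines $L_\sigma\subset\CH_\sigma$. We regard $\nabla^\kappa f$ as a section on $P$ of the line bundle
\[\mathcal N=\bigotimes_\sigma\omega_\sigma^{k+\kappa_\sigma}\otimes(\CH_\sigma/L_\sigma)^{\kappa_\sigma}.\]
By the Leibniz rule, its value where $L_\sigma=\omega_\sigma$ for all $\sigma$ is
\begin{equation}\label{eq:top}
\pm\prod_\sigma k(k+1)\cdots(k+\kappa_\sigma-1)\cdot f .
\end{equation}

\begin{prop}\label{fold}
Suppose that $k\geq1$, that $k+\kappa_\sigma\leq p$ for all $\sigma$, and that $f$ is nonzero at some superspecial point. Then $\nabla^\kappa f$ vanishes identically on no $\CG$-orbit in $P(\BF)$.
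\end{prop}
\begin{proof}
Let $Z\subset P$ be the common zero locus of the $\CG$-translates of $\nabla^\kappa f$, and suppose that $Z\neq\emptyset$. Since $P\to X$ is proper, Lemma \ref{stable} gives a point $(y,L)\in Z$ with $y$ supersingular. By Lemma \ref{approx},
\begin{itemize}
\item[$(*)$] whether a supersingular point of $P$ lies in $Z$ depends only on the isomorphism class of its polarized Dieudonn\'e module with $\CO_F$-action and lines.
\end{itemize}

\emph{Step 1: depth.} Let $M$ be the Dieudonn\'e module of $y$, and let $\tilde L_\sigma\subset M_\sigma$ be the preimage of $L_\sigma$. Identify $M[1/p]$ with the isocrystal of $E\otimes\CO_F$, and let $\Lambda$ be the Dieudonn\'e module of the latter. Choose $\Pi\in\End(E[p^\infty])$ with $\Pi^2=-p$. The chain $(\Pi^a\Lambda_\sigma)_{a\in\BZ}$ is an edge of the Bruhat--Tits tree of $M_\sigma[1/p]$. The \emph{depth} of a lattice is its distance to this edge. The operators $\bF$ and $\bV$ preserve depth, because $\bF\Lambda=\bV\Lambda=\Pi\Lambda$.

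A lattice of depth $m\geq1$ has the form $\langle x,p^m\Pi x\rangle$ for a nonzero vector $x$. Exactly one of its sublattices of colength one has depth $m-1$; the others have depth $m+1$. The lattices
\begin{equation}\label{eq:pencil}
\langle x+zp^{m-1}\Pi x,\ p^m\Pi x\rangle\quad(z\in\BF),\qquad\langle px,\ p^{m-1}\Pi x\rangle\quad(z=\infty)
\end{equation}
form the projective line of sublattices of colength one in $\langle x,p^{m-1}\Pi x\rangle$. The member $z=\infty$ has depth $<m$.

Fix $\fp$, and let $m$ be the largest depth of the $M_i$ and $\tilde L_i$ above $\fp$. Suppose that $m\geq1$. We will find a point of $Z$ with smaller $m$ and the same lattices at the other primes.

\emph{Step 2: points of $Z$.} For $b\in\CO_\fp$, the automorphism $1+bp^{m-1}\Pi$ of the isocrystal has reduced norm in $1+p^m\CO_\fp$. Multiply it by an element of $1+p^m\End(E[p^\infty])\otimes\CO_\fp$ to get an element $g_b$ of norm one. The correcting factor fixes all lattices of depth $\leq m$. Thus $g_b$ preserves the polarization and fixes the lattices of depth $<m$. It moves a lattice of depth $m$ in the $i$-th component to the member $z=\sigma_i(b)$ of \eqref{eq:pencil}. By $(*)$, the points with lattices $(g_bM,g_b\tilde L)$ lie in $Z$.

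\emph{Step 3: a rational curve through them.} Let $J$ be the set of $j$ for which $M_j$ has depth $m$. For $j\in J$, the maximality of $m$ forces
\[\bF M_{j-1}=\bV M_{j+1}=\tilde L_j,\]
and this lattice has depth $m-1$. In particular $j\pm1\notin J$. Renumber so that $0\notin J$, and take indices in $\{0,\dots,n-1\}$.

Put $M^+_j=p^{-1}\bF M_{j-1}$ for $j\in J$, and $M^+_\sigma=M_\sigma$ in all other components. This is the Dieudonn\'e module of an abelian variety $B^+$. For each $j\in J$, it has the quotient $M_j^+/pM_j^+$, killed by $\bF$ and $\bV$. This gives a subgroup $\alpha_p^2\subset B^+$ with cotangent space $M_{j-1}/pM_{j-1}$. Divide $B^+$ by a varying $\alpha_p$ in each of these subgroups. The transported quasi-polarization is prime to $p$ on every fibre, since in each component the new lattice has the same volume as the old one. We obtain a morphism
\[\prod_{j\in J}\BP(M_{j-1}/pM_{j-1})\longrightarrow\bigcap_{j\in J}H_j .\]
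On this family, $\CH_i$ is constant for $i\notin J$, and $\omega_{j-1}$ is the tautological line for $j\in J$. The line $\omega_i$ is constant if $i,i+1\notin J$.

Now define $\varphi:\BP^1\to P$, with coordinate $t$, as follows.
\begin{itemize}
\item For $j\in J$, let $\omega_{j-1}$ be the member $z=t^{p^{j-1}}$ of the line \eqref{eq:pencil} attached to $\bV M_j$, and let $L_j=\omega_j$.
\item If $\tilde L_i$ has depth $m$, let $L_i$ be the member $z=t^{p^i}$ of the line attached to $\tilde L_i$.
\item Keep the other $L_\sigma$ constant.
\end{itemize}
For $t=\sigma_0(b)$ we recover the point of Step 2. So $\varphi(\BF_{p^n})\subset Z$.

\emph{Step 4: its degree.} We bound $\deg\varphi^*\mathcal N$. By \eqref{eq:onH}, an index $j\in J$ contributes $kp^j$. The index $j-1$ contributes at most $-(k+\kappa_{j-1})p^{j-1}+\kappa_{j-1}p^{j-1}$. Together they give at most $k(p-1)p^{j-1}\leq(p-1)p^j$. Any other index $i$ contributes at most $\kappa_ip^i\leq(p-1)p^i$. Hence
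\[\deg\varphi^*\mathcal N\leq\sum_{i=0}^{n-1}(p-1)p^i=p^n-1 .\]
A section of $\varphi^*\mathcal N$ with $p^n$ zeros is zero. So $\varphi(\infty)\in Z$, and all its lattices above $\fp$ have depth $<m$.

\emph{Step 5: conclusion.} Repeating this at all $\fp$, we reach a point of $Z$ whose lattices all have depth zero. There $\bF M_{i-1}=\bV M_{i+1}=\tilde L_i$ for all $i$, so the point is superspecial and $L_\sigma=\omega_\sigma$.

All superspecial points have isomorphic polarized Dieudonn\'e modules. Indeed, the fixed lattice of $p^{-1}\bF^2$ is free of rank one over $\BZ_{p^2}[\bF]\otimes\CO_F$, by Nakayama's lemma. Two polarizations differ by a unit of $\CO_{F,p}$, and every such unit is the reduced norm of an automorphism. By $(*)$, the set $Z$ contains every superspecial point equipped with its Hodge lines. The constant in \eqref{eq:top} is prime to $p$, so $f$ vanishes on the superspecial locus. This is a contradiction.
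\end{proof}

Theorem \ref{bpf} follows from Proposition \ref{ssp} and the case $\kappa=0$ of Proposition \ref{fold}.

\section{Density of CM points}\label{s3}
Let $\bx\in Y(\BF)$ be a point above the reduction of $A$ with $\eta=1$. Let $K_\fl^1\subset\CG$ be the group of elements of $K_\fl^\times$ of norm one.

\begin{thm}\label{density}
Let $\gamma_1,\dots,\gamma_r\in K_\fl^\times$ be pairwise distinct modulo $K^\times F_\fl^\times$. For $g\in\CG$ put $[g]=(\gamma_ig\gamma_i^{-1})_i$. Let $a_n\in F_\fl^\times$ tend to $0$, and set
\[\Xi_n=\{(\bx,\dots,\bx)[t\,\bh(a_n)]:\ t\in K_\fl^1\}.\]
Then the Zariski closure of $\bigcup_n\Xi_n$ in $Y_U^r$ contains the image of $(\bx\CG)^r$.
\end{thm}

Write $\bh_n=\bh(a_n)$ and $D=\End^0_F(A_\BF)$. Either $D=K$, or $D$ is a quaternion algebra.

\begin{proof}[Proof when $D=K$]
The closure of $\bigcup_{n\geq M}\Xi_n$ in $Y_U^r$ is independent of $M$ for large $M$; call it $Z_U$. The transition maps are finite, so $Z=\varprojlim_{U_\fl}Z_U$ maps onto each $Z_U$. By \eqref{eq:conj}, for each $b\in F_\fl$ the elements $\bh_n^{-1}\exp(a_n^2b/\vartheta)\bh_n$ tend to $\bn(b)$. Hence $Z$ is stable under $[\bn(b)]$.

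Let $\xi\in Z$ lie over the generic point of a component $V$ of $Z_U$ of maximal dimension. By transcendence degree, every $\xi[\bn(b)]$ lies over a generic point of $Z_U$. This is hypothesis (ii) of Lemma \ref{mono}.

To check (i), represent each quadruple by the abelian variety with Tate module $\eta(\wh\CO_K^{(p)})$. Let $\alpha:B_i\to B_j$ be a nonzero $\CO_F$-linear homomorphism, and spread it out over a variety dominating $V$. For infinitely many $n$ it specializes at a point of $\Xi_n$, giving an element $\alpha_n\in D^\times=K^\times$.

These elements are integral away from $\fl$. They are bounded at the infinite places, because $\tr(\alpha_n\ov\alpha_n)=\tr(\alpha^\dagger\alpha)$. Integrality at $\fl$ says that $\bh_n^{-1}(\alpha_n\gamma_i/\gamma_j)\bh_n$ is bounded. Write $\alpha_n\gamma_i/\gamma_j=c_n+s_n/\vartheta$. By \eqref{eq:conj}, the $c_n$ are bounded and $s_n\to0$. So the $\alpha_n$ lie in a finite set, and some $s_n$ is zero. The hypothesis on the $\gamma_i$ now gives $i=j$ and $\alpha_n\in F$. Specialization is injective, so $\alpha\in F$.

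By Lemma \ref{mono}, the closure of $\xi$ is $\CG^r$-stable. Its image $V$ contains a point of some $\Xi_n$. Therefore $V$ contains the image of the whole orbit $(\bx\CG)^r$.
\end{proof}

\begin{proof}[Proof when $D$ is a quaternion algebra]
We use \cite[Cor.~2.10]{CV} in the following form. Let $H\subset\wh D^\times$ and $\mathcal K\subset\wh K^\times$ be compact open subgroups. For $z\in D_\fl^\times$ outside finitely many classes of $K^\times\backslash\wh D^\times/H$, the set $\{(\gamma_itz)_i:t\in\mathcal K\}$ is a union of fibres of
\[\Nrd:(D^\times\backslash\wh D^\times/H)^r\longrightarrow(F_+^\times\backslash\wh F^\times/\Nrd H)^r .\]

Choose a compact open $H'\subset\wh D^\times$ whose elements of norm one lie in $U$ away from $p$ and are $\equiv1\pmod{p^N}$ at $p$. Here $N\geq1$ is at least the Igusa level, if there is one. By Chevalley's theorem on units, we can choose $H$ such that
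\[\gamma_iH\gamma_i^{-1}\subset H'\ \text{ for all }i,\qquad F^\times\cap\Nrd H\subset(F^\times\cap H')^2 .\]
Choose $\mathcal K$ inside $K^1_\fl\cdot(H\cap F_\fl^\times\wh K^{(\fl)\times})$.

Let $(g_i)\in\CG^r$. The tuples $(g_i\gamma_i)_i$ and $(\gamma_i\bh_n)_i$ have the same reduced norm, and the $\bh_n$ meet infinitely many classes. So for some $n$ and some $t\in K^1_\fl$,
\[\gamma_it\,\bh_n\gamma_i^{-1}=b_ig_ih_i,\qquad b_i\in D^\times,\quad h_i\in\gamma_iH\gamma_i^{-1}.\]
After moving an element of $F^\times\cap H'$ from $b_i$ to $h_i$, both have norm one and $h_i\in H'$. Then $b_i\equiv1\pmod{p^N}$, so $b_i$ fixes $\bx$. Hence $\bx\gamma_it\,\bh_n\gamma_i^{-1}=\bx g_i$ in $Y_U$ for all $i$.
\end{proof}

\section{The Eisenstein series and its $p$-adic properties}\label{s4}
Fix $\lambda\in\CX$. We express the L-values of a cell as toric periods in \S\ref{ss:per}. We then compute the Fourier coefficients in \S\ref{ss:four}, and the valuations at CM points in \S\ref{ss:val}.

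\subsection{The period formula}\label{ss:per}
The group $G(\BA_{F,f})$ acts on Schwartz functions on $\BA_{K,f}$ by $(g\Phi)(x)=\Phi(g^{-1}x)$. For $z$ in the product of upper half planes, define by analytic continuation
\begin{gather*}
\mathsf F_\Phi(\alpha,s)=\int_{\BA_{F,f}^\times}\Phi(u\alpha)\lambda(u)|u|^{2s}d^\times u,\\
\BE(\Phi)(z)=\frac{\Gamma(k)^d}{\sqrt{D_F}\,(-2\pi i)^{kd}}\sum_{x\vartheta+y\in K^\times/F^\times}\frac{\mathsf F_\Phi(x\vartheta+y,s)}{\mathrm N(xz+y)^k\,|\mathrm N(xz+y)|^{2s}}\bigg|_{s=0}.
\end{gather*}
Let $\delta^\kappa_k$ be the Maass--Shimura operator. Differentiating term by term gives
\begin{equation}\label{eq:E}
\mathcal E(\Phi):=\Big(\frac{2\pi i}{\Omega_\infty}\Big)^{k\Sigma+2\kappa}\delta_k^\kappa\BE(\Phi)(\vartheta)=\pm C\sum_{\alpha\in K^\times/F^\times}\frac{\mathsf F_\Phi(\alpha,s)}{\lambda_\infty(\alpha)\,\mathrm N_{K/\BQ}(\alpha)^s}\bigg|_{s=0},
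\end{equation}
with a fixed sign. In particular $\mathcal E(t\Phi)=\lambda(t)\mathcal E(\Phi)$ for $t\in K^\times\BA_{F,f}^\times\subset\BA_{K,f}^\times$.

For a place $w\nmid\fl$ of $K$, let $\Phi_w^0=\mathbf 1_{\CO_w}$ if $\lambda_w$ is unramified, and $\Phi^0_w=\lambda_w^{-1}\mathbf 1_{\CO_w^\times}$ otherwise. For $\beta\in F_\fl^\times$ and $r\geq r_0$, define $\Phi_{\beta,r}=\bigotimes\Phi_v$ as follows.
\begin{itemize}
\item If $v\ne\fl$ is inert, $\Phi_v=\Phi_w^0$.
\item If $v\ne\fl$ is ramified, $\Phi_v=\Phi_w^0+\lambda(\varpi_w)^{-1}\varpi_w\Phi_w^0$.
\item If $v=w\ov w\neq\fl$ is split, $\Phi_v=\Phi_w\otimes\Phi^0_{\ov w}$, where $\Phi_w(x)=\int\phi_w(u)\psi_w^0(ux)\,du$. Here $\phi_w=\mathbf 1_{\CO_w}$ if $\lambda_w$ is unramified, and $\phi_w=\lambda_w\mathbf 1_{\CO_w^\times}$ otherwise. In case (O) we take $w\in\Sigma_p$ when $v\mid p$.
\item At $\fl$, let $\phi=\mathbf 1_{\beta(1+\fl^r)}$ and $\check\phi(y)=\int\phi(b)\psi_\fl(by)\,db$, with $db$ dual to $dy$. Put
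\[\Phi_\fl(x\vartheta+y)=\lambda^{-1}(x)\mathbf 1_{\CO_\fl^\times}(x)\,\check\phi(y/x).\]
\end{itemize}
For $a\in F_\fl^\times$ we have
\begin{equation}\label{eq:dil}\bd(a)\Phi_{\beta,r}=|a|\,\Phi_{\beta/a,r}.\end{equation}
The element $\bn(b)$ multiplies $\phi$ by $\psi_\fl(-b\,\cdot)$. Since $\phi$ vanishes near $0$,
\begin{equation}\label{eq:avg}
\text{the average of $\bn(b)\Phi_{\beta,r}$ over a large ball in $F_\fl$ is zero.}
\end{equation}
This average is a finite sum divided by a power of $\ell$.

Let $\mathcal C$ be the quotient of $\BA_{K,f}^\times/K^\times\BA_{F,f}^\times$ by the maximal compact subgroups of $K_v^\times/F_v^\times$ for all $v\neq\fl$. Write $\mathcal C=\Delta\times\Gamma$ with $\Delta$ finite. By the choice of the $\Phi_v$, the function $t\mapsto\lambda(t)^{-1}\mathcal E(t\Phi_{\beta,r})$ factors through $\mathcal C$. Put
\[\Theta_{\beta,r}(t)=\sum_{\delta\in\Delta}\lambda(t\delta)^{-1}\mathcal E(t\delta\,\Phi_{\beta,r}).\]
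This is a locally constant function on $\Gamma$. We give $\Gamma$ the Haar measure that restricts to $dy$ on $\fc$; its total mass is a power of $\ell$.

\begin{prop}\label{period}
Fix $r$, and let $|\beta|$ be large. For a finite order character $\chi$ of $\Gamma$, the integral $\int_\Gamma\chi^{-1}\Theta_{\beta,r}$ is a $p$-adic unit times $\CL(\lambda\chi)$ if $\lambda\chi\in\CX(\beta,r)$, and is zero otherwise. Consequently
\[\min_{t\in\Gamma}\ \ord_p\Theta_{\beta,r}(t)=\min_{\lambda'\in\CX(\beta,r)}\ord_p\CL(\lambda').\]
\end{prop}
\begin{proof}
Put $\lambda'=\lambda\chi$. Unfolding \eqref{eq:E} turns the integral into $\pm C$ times the value at $s=0$ of Tate's integral $\int_{\BA_{K,f}^\times}\Phi_{\beta,r}(t)\lambda'(t)|t|^sd^\times t$. Here the maximal compact subgroup of $K_v^\times/F_v^\times$ has volume $1$ for $v\ne\fl$.

At an inert $v\neq\fl$ the local factor is $L(s,\lambda'_v)$. At a ramified $v$ it is $\frac12(1+|\varpi_w|^s)L(s,\lambda'_v)$. At a split $v$ it is $G(\lambda'_w|\cdot|^s)L(s,\lambda'_v)$, and $G(\lambda'_w)$ is a $p$-adic unit if $w\nmid p$.

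The function $\check\phi(y)$ is a multiple of $\psi_\fl(\beta y)$ on a ball of radius $O(|\beta|^{-1})$, and is zero elsewhere. Moreover $\vartheta\exp(y/\vartheta)=c\,(\vartheta+y')$, with $c=1+O(y^2)$ and $y'=y+O(y^3)$ in $F_\fl$. So for large $|\beta|$, independently of $\chi$, the factor at $\fl$ is
\[\lambda'_\fl(\vartheta)\int\check\phi(y)\psi_\fl(-\beta(\lambda')y)\,dy=\lambda'_\fl(\vartheta)\,\phi(\beta(\lambda')).\]
The characters in the cell have no Euler factor at $\fl$. This proves the first claim. The second follows by Fourier inversion on a finite $\ell$-group.
\end{proof}

\subsection{Fourier coefficients}\label{ss:four}
Let $\Phi=\Phi_{\beta,r}$. By Poisson summation,
\begin{equation}\label{eq:q}
\BE(\Phi)=\frac1{D_F}\sum_{\nu\gg0}\mathrm N(\nu)^{k-1}\prod_vW_{\Phi_v}(\nu)\,q^\nu,\qquad W_{\Phi_v}(\eta)=\int_{F_v^\times}\tilde\Phi_v(u,\eta/u)\lambda_v^*(u)\,d^\times u,
\end{equation}
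where $\tilde\Phi_v(x,b)=\int\Phi_v(x\vartheta+y)\psi_v(-by)\,dy$. The constant term is invariant under $\bn(F_\fl)$, so it vanishes by \eqref{eq:avg}. The same formula holds for $g\Phi$ whenever $g_\fl\in\bd(F_\fl^\times)$. The function $(z,g)\mapsto\BE(g\Phi)(z)$ is a holomorphic Hilbert modular form of weight $k$, whose level is the stabilizer of $\Phi$.

The integrand defining $W_{\Phi_v}$ is $\CO_v^\times$-invariant. So $W_{\Phi_v}(\eta)$ is a finite sum over $u=\varpi_v^j$, and the coefficients in \eqref{eq:q} lie in a number field. We have $W_{\bd(a)\Phi_v}(\eta)=|a|W_{\Phi_v}(a\eta)$ and $W_{\Phi_\fl}=\phi$.

We now choose $\varsigma\in G^1(\BA_{F,f})$, with $\varsigma_\fl=1$, and study
\[o_v(\eta)=\ord_p\big(|\fd|_v\,|\eta|_v^{1-k}\,W_{\varsigma_v\Phi_v}(\eta)\big)\qquad(v\neq\fl).\]
We use that $\lambda_v^*(\varpi_v)|\varpi_v|^{1-k}$ is a $p$-adic unit for every $v$.

(a) For almost all $v$, we have $v\nmid p\fd$ and $\Phi_v=\mathbf 1_{\CO_v\vartheta+\CO_v}$. Call these places \emph{good}, and take $\varsigma_v=1$. Then
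\begin{equation}\label{eq:sph}W_{\Phi_v}(\eta)=\sum_{j=0}^{v(\eta)}\lambda_v^*(\varpi_v)^j ,\end{equation}
so $o_v\geq0$, with equality on units.

(b) Let $v=w\ov w$ be any other split place. Let $e_w,e_{\ov w}$ be the idempotents of $K_v$, and put $c=-2\vartheta_w$. Define $\varsigma_v$ by $e_{\ov w}\mapsto\vartheta$ and $e_w\mapsto c^{-1}$; its determinant is $1$. If $\psi_v(y/c)=\psi_w^0(c'y)$, then
\[W_{\varsigma_v\Phi_v}(\eta)=|c|^{-1}\sum_j\Phi^0_{\ov w}(\varpi_v^j)\,\phi_w(c'\eta\varpi_v^{-j})\,\lambda_v^*(\varpi_v)^j .\]
For $v\mid p$, the element $c$ generates $\fd_v$ and $c'$ is a unit. In all cases $o_v\geq0$, with equality when $c'\eta$ is a unit.

(c) Let $v$ be non-split. The local factor of $\mathsf F_\Phi(\cdot,0)$ is $L(0,\lambda_v)\lambda_v^{-1}$, so $W_{\Phi_v}$ is the function $W_v$ of \S\ref{ss:main}. If $v\nmid p$, take $\varsigma_v=1$. Then $o_v\geq0$, since $\tilde\Phi_v$ is $p$-integral. If $v\mid p$, we are in case (G). Take $\varsigma_v=\bn(b)$ with $\varsigma_v\CO_{K,v}=\CO_v\vartheta+\CO_v$. This changes $W_v$ by roots of unity and turns it into \eqref{eq:sph}, so again $o_v\geq0$. In both cases, $m_v^\pm$ is the infimum of $o_v$ on $\tau_v=\pm1$.

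For non-split $v\ne\fl$ we also have
\begin{equation}\label{eq:min}
\min(m_v^+,m_v^-)=\begin{cases}\inf_{x\in K_v^\times}\ord_p(\lambda_v(x)-1)&\text{if $\lambda_v$ is ramified},\\0&\text{otherwise.}\end{cases}
\end{equation}
The first case is \cite[Cor.~4.2]{He}. In the second, take $\eta$ of largest absolute value in the support of $W_v$. The sum then has a single term, and $o_v(\eta)=0$.

\subsection{Valuations at CM points}\label{ss:val}
In case (G), let $Y$ be the scheme of bases from \S\ref{ss:mod}. As $p$ is unramified in $K$, the action of $\CO_K$ splits the Hodge filtration of $A$ over $\ov\BZ_p$. Let $\bx$ be given by the N\'eron differential and a generator of this complement. In case (O), let $Y$ be an Igusa variety of large level, and let $\bx$ be given by the $\Sigma_p$-torsion of $A$.

\begin{prop}\label{val}
Let $\Phi=\Phi_{\beta,r}$ and $\mu=\mu^{\tau_\fl(\beta)}$, and let $t$ run over $\BA_{K,f}^{(p)\times}$.
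\begin{enumerate}
\item We have $\ord_p\mathcal E(gt\Phi)\geq\mu$ for all $t$ and all $g\in\CG$.
\item If $\mu<\infty$, then for each $t$ there is a regular function $f_t$ on some $Y_U$ with $p^{-\mu}\mathcal E(gt\Phi)\equiv f_t(\bx g)\pmod\fm$ for all $g\in\CG$.
\item If $\mu<\infty$, then some $f_t$ is not identically zero on $\bx\CG$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\BE_t$ be the form $(z,g)\mapsto\BE(gt\Phi)(z)$, with $g\in G^1(\BA_{F,f})$, on the connected Hilbert modular variety. In case (G) its level is prime to $p$. In case (O) it has $\mu_{p^N}$-level structure at $p$, because $\Phi_w$ is $\CO_w$-periodic and $\Phi^0_{\ov w}$ is supported in $\CO_{\ov w}$.

Put $a=\mathrm N_{K/F}t$, and expand $\BE_t$ at the cusp $(\infty,\bd(a)\varsigma t^{-1})$. The element $\varsigma_p$ carries $\CO_{K,p}$ to $\CO_{F,p}\vartheta+\fd_p^{-1}$, and in case (O) it carries the $\Sigma_p$-part to $\fd_p^{-1}$. So this expansion is the algebraic $q$-expansion at a Tate object. By \eqref{eq:q}, its $\nu$-th coefficient has valuation $\sum_{v\neq\fl}o_v(a_v\nu)$ if $a_\fl\nu\in\beta(1+\fl^r)$, and is zero otherwise.

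By class field theory, the kernel of $\tau$ on $\BA_{F,f}^\times$ is $F_+^\times\mathrm N_{K/F}\BA_{K,f}^\times$. By weak approximation, every element of this kernel has the form $a\nu$, up to an arbitrarily small change at $p$. So (a)--(c) and \eqref{eq:mu} show that the least valuation of these coefficients, over all $t$ and $\nu$, is $\mu$. In case (O) it is attained with $\nu$ prime to $p$. If $\mu=\infty$, all the $\BE_t$ vanish and (1) holds. Assume now that $\mu<\infty$.

\emph{Case \textup{(G)}.} By the $q$-expansion principle \cite{Ra}, the forms $p^{-\mu}\BE_t$ are integral, and one of them has nonzero reduction. By \cite[Thm.~2.4.5]{Ka}, $\mathcal E(gt\Phi)$ is the value of $\nabla^\kappa\BE_t$ at the translate of $A$ by $g$, with its N\'eron differential and CM splitting. This proves (1) and (2). Part (3) follows from Propositions \ref{ssp} and \ref{fold}. The hypothesis for $k=p-1$ holds by \eqref{eq:avg}.

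\emph{Case \textup{(O)}.} Katz's operator $\theta^\kappa$ on $p$-adic modular forms multiplies the $\nu$-th coefficient by $\nu^\kappa$. Up to a fixed unit, the value of $\theta^\kappa\BE_t$ at the translate of $A$ by $g$ is $\mathcal E(gt\Phi)$ \cite[\S2.6]{Ka}. The Igusa varieties are irreducible \cite[\S4]{DR}. So the forms $p^{-\mu}\theta^\kappa\BE_t$ are integral, and one of them has nonzero reduction. This proves (1) and (2). As $Y_U$ is irreducible and finite over the ordinary locus, Lemma \ref{stable}(2) shows that $\bx\CG$ is dense in $Y_U$. This proves (3).
\end{proof}

\section{The stable valuation of Hecke L-values}\label{s5}
\subsection{Proof of Theorem \ref{main}}
Every element of $\mathcal C$ has a representative in $\BA_{K,f}^{(p)\times}$, where $\lambda$ takes $p$-adic unit values. So part (1) follows from Propositions \ref{period} and \ref{val}(1).

\subsubsection{Equality in each cell}
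We may assume that $\mu=\mu^\epsilon$ is finite. Suppose that there is a sequence $\beta_n\to\infty$ of sign $\epsilon$ such that $\ord_p\CL>\mu$ on all of $\CX(\beta_n,r)$. Passing to a subsequence, write $\beta_n=\beta a_n^{-2}$ with $a_n\to0$. Put $\Phi=\Phi_{\beta,r}$. Take $t_1$ as in Proposition \ref{val}(3). For $\delta\in\Delta$ choose $t_\delta\in\BA_{K,f}^{(p)\times}$ representing $t_1\delta$, and let $\gamma_\delta$ be its component at $\fl$.

The $\gamma_\delta$ are pairwise distinct modulo $K^\times F_\fl^\times$. Otherwise some $\delta\neq1$ is represented by an idele $u$ with $u_\fl=1$. A power of $u$ is then the product of an element $\alpha\in K^\times$, a central idele, and an idele that is trivial at $\fl$ and compact modulo the centre. The component at $\fl$ shows that $\alpha\in F$. So each $u_v$ is compact modulo the centre, and $\delta=1$.

By \eqref{eq:dil}, $\Phi_{\beta_n,r}=|a_n|^{-2}\,a_n\bh(a_n)\Phi$. By Proposition \ref{period}, $\Theta_{\beta_n,r}(t_1t)$ has valuation $>\mu$ for all $t\in K^1_\fl$ and all large $n$. This says that
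\[\sum_{\delta\in\Delta}\lambda(t_\delta)^{-1}f_{t_\delta}\big(\bx\gamma_\delta t\,\bh(a_n)\gamma_\delta^{-1}\big)=0\quad\text{in }\BF .\]
By Theorem \ref{density}, $\sum_\delta\lambda(t_\delta)^{-1}f_{t_\delta}(\bx g_\delta)=0$ for all $(g_\delta)\in\CG^\Delta$. Varying $g_1$ alone, we see that $f_{t_1}$ is constant on $\bx\CG$. By \eqref{eq:avg} the constant is zero, contrary to the choice of $t_1$.

\subsubsection{Zariski density}
Suppose that the characters in $\CX^\epsilon$ with valuation $\mu^\epsilon$ are not dense. By Laurent's theorem \cite{La}, they lie in finitely many torsion cosets of proper subtori. Then there are nonzero $y_1,\dots,y_s\in\fc$ such that each of these characters $\lambda'$ satisfies $\tr_{F_\fl/\BQ_\ell}(\beta(\lambda')y_j)\in\BZ_\ell$ for some $j$.

Choose $\beta$ of sign $\epsilon$ with all $\tr(\beta y_j)\neq0$. Choose $r$ so large that the absolute values of these traces are constant on $\beta(1+\fl^r)$. For large $n$, the cell $\CX(\ell^{-2n}\beta,r)$ contains none of our characters. This contradicts what we have just proved, and completes part (2).

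\subsubsection{The case $F_\fl=\BQ_\ell$}
The modular form attached to $\Phi=\Phi_{1,r_0}$ is defined over a number field $L$. Enlarge $L$ so that it contains the values of $\lambda$ on finite ideles, and so that $A$, its endomorphisms and its differential are defined over $L$. Let $\rho:\Gal(\ov\BQ/L)\to\wh\CO_K^\times$ give the action on the Tate module of $A$. Shimura's reciprocity law (\cite{Sh}; see also \cite[Thm.~2.4.5]{Ka}) says that
\[\sigma\,\mathcal E(g\Phi)=\mathcal E(\rho(\sigma)g\Phi)\qquad\text{for all }g\in G(\BA_{F,f}),\ \sigma\in\Gal(\ov\BQ/L).\]
By \eqref{eq:dil}, it follows that $\sigma\Theta_{\beta,r_0}(t)=\lambda(\rho(\sigma))\Theta_{\beta,r_0}(\rho(\sigma)t)$ for every $\beta$.

The decomposition group at our place above $p$ has open image under the $\ell$-adic cyclotomic character. Say the image contains $1+\ell^r\BZ_\ell$, with $r\geq r_0$. Proposition \ref{period} then gives
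\[\ord_p\CL(\lambda\chi^u)=\ord_p\CL(\lambda\chi)\qquad(u\in1+\ell^r\BZ_\ell)\]
for all $\chi$ of large order.

Let $\lambda\chi$ and $\lambda\chi'$ lie in one cell $\CX(\beta,r)$, with $|\beta|$ large. Then $\chi'$ agrees on $\fc$ with $\chi^u$, for some $u\in1+\ell^r\BZ_\ell$. The quotient $\chi'\chi^{-u}$ has bounded order, so it is a power of $\chi^{\ell^r}$. Hence $\ord_p\CL$ is constant on the cell, and (3) follows from (2).\qed

\subsection{Proof of Corollary \ref{cor}}
For each non-split $v\neq\fl$, choose a sign $\epsilon_v$ that attains the minimum in \eqref{eq:min}, with $\epsilon_v=+$ at the good places. Then $\sum m_v^{\epsilon_v}=\mu_0$, and $\mu^\pm\geq\mu_0$.

(1) The reduction of $\lambda^*\tau$ on $\BA_F^\times$ defines a nontrivial Galois character of $F$. It cannot be trivial on the whole nontrivial coset of $\Gal(\ov\BQ/K)$. By Chebotarev's theorem, some good inert $v$ has $\lambda^*(\varpi_v)\not\equiv-1$. Then $m_v^+=m_v^-=0$ by \eqref{eq:sph}. So $\prod\epsilon_v$ can be changed at no cost.

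(2) For non-split $v$, put $\epsilon_v'(\lambda)=\epsilon(\frac12,\lambda_v^*,\psi_v\circ\tr)/\lambda_v^*(2\vartheta)$. The root number of a self-dual $\lambda$ is $\prod_v\epsilon'_v(\lambda)$. The residual root number of \cite{He} is, by definition, this product modulo $\fm$. Only the factor at $\fl$ varies in $\CX$.

Suppose that $\fl$ is non-split and $\chi$ has large conductor, and put $\beta=\beta(\lambda\chi)$. Deligne's twisting formula \cite[Lemme~4.16]{De} and the theorem of Fr\"ohlich--Queyrut \cite{FQ} give
\[\epsilon(\tfrac12,\lambda^*_\fl\chi_\fl,\psi_\fl\circ\tr)=\lambda_\fl^*(-\beta\vartheta/2)^{-1}\,\epsilon(\tfrac12,\chi_\fl,\psi_\fl\circ\tr)=\lambda_\fl^*(-\beta\vartheta/2)^{-1}\chi_\fl(\vartheta).\]
Hence
\begin{equation}\label{eq:root}\epsilon'_\fl(\lambda\chi)=\lambda_\fl^*(\beta\,\mathrm N_{K/F}\vartheta)^{-1},\end{equation}
which is $\tau_\fl(\beta)$ in the self-dual case. This proves the first claim. For $\epsilon=\prod_{v\neq\fl}\epsilon_v$ we have $\mu^\epsilon=\mu_0<\infty$. By Theorem \ref{main}, the class $\CX^\epsilon$ contains infinitely many characters with nonzero L-value. So it is the class of root number $+1$, and $\prod_{v\neq\fl}\epsilon_v=\prod_{v\neq\fl}\epsilon'_v(\lambda)$.

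Suppose that $\fl$ splits. Apply the last identity with $\fl$ replaced by a good inert prime, at which $\epsilon_v=\epsilon'_v=1$. It shows that $\prod\epsilon_v$ is the root number of $\lambda$. If this is $+1$, then $\mu^+=\mu_0$.

(3) The conjecture concerns case (O). It asks for a constant valuation in $\BQ_{\geq0}$ on $\CX$ when $\CX$ is not residually self-dual. In the self-dual case, and in the residually self-dual case with $p>2$, it asks for a constant in $\BQ_{\geq0}\cup\{\infty\}$ on each level set of the (residual) root number. The constant must be attained by all but finitely many characters in rank one, and by a Zariski dense set in higher rank. By \eqref{eq:root}, read modulo $\fm$ in the residual case, the nonempty level sets are our classes $\CX^\epsilon$ up to finitely many characters. So the conjecture follows from Theorem \ref{main} and part (1).\qed

\begin{remark}\label{sharp}
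Suppose that $p$ is unramified in $K$ and not ordinary, that $\lambda$ is unramified above $p$, and that $k=p+1$ and $\kappa=0$. By \eqref{eq:q}, the $q$-expansion of $\BE_t$ is congruent modulo $\fm$ to that of the weight two Eisenstein series formed with $\lambda|_{\BA_F^\times}|\cdot|^{1-p}$. So the reduction of $\BE_t$ is divisible by the Hasse invariant, and it vanishes on the Hecke orbit of $A$. By Proposition \ref{period}, $\ord_p\CL(\lambda')>0$ for all but finitely many $\lambda'\in\CX$. The formula of Theorem \ref{main} thus fails in this weight whenever $\mu^\epsilon=0$.
\end{remark}

\end{document}
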